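\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, a4wide, enumerate}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}

\title[Saddle hyperbolicity and Kummer rigidity]{Saddle hyperbolicity and Kummer rigidity for automorphisms of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\bb}{\mathbb{B}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\fr}{\partial}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\rest}[1]{\vert_{#1}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\sad}{\mathcal{S}}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
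\newtheorem{corintro}{Corollary}
\renewcommand{\thecorintro}{\Alph{corintro}}
\newtheorem{step}{Step}

\begin{document}

\begin{abstract}
We prove that a positive entropy automorphism of a K3 surface is a Kummer example as soon as the
unstable manifolds of its saddle points have bounded area in a single ball meeting the support of the
measure of maximal entropy. In particular no such automorphism is uniformly hyperbolic on this support,
and on a non-rational compact K\"ahler surface, saddle hyperbolicity forces the surface to be a torus.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be an automorphism of a compact K\"ahler surface $X$, with positive topological entropy.
It has two Green currents $T^\pm$, and their product $\mu=T^+\wedge T^-$ is the unique measure of
maximal entropy. This gives two Julia sets: the intersection $J=J^+\cap J^-$ of the supports of $T^+$
and $T^-$, and the support $J^*\subset J$ of $\mu$, in which saddle periodic points are dense.

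For polynomial automorphisms of $\cc^2$, Dujardin \cite{dujardin} showed that uniform hyperbolicity on
$J^*$ controls the whole dynamics: it implies that $J=J^*$ and that Axiom A holds. On a K3 surface the
analogous implication would be drastic. Since $f$ preserves a volume form, every point is non-wandering.
An Axiom A automorphism would thus be Anosov, which is excluded by the work of Ghys \cite{ghys}.
The difficulty is that very little is known about $J^*$. It can be a proper subset of $X$, as in McMullen's examples with
Siegel disks \cite{mcmullen}, and it is not even known to have positive volume in general. So nothing obviously
prevents $J^*$ from being a horseshoe. The method of \cite{dujardin} does not apply here, because it relies on
dissipativity and on the freedom to perturb the Jacobian.

We show that this never happens, and that a much weaker property, which is local and involves only
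unstable manifolds, already determines the dynamics. Recall that a K3 automorphism is a
{\em Kummer example} if $X$ is the minimal resolution of the quotient of a complex torus by a finite
group, and $f$ is induced by an affine automorphism of the torus. If $q$ is a saddle point in a
coordinate ball $B$, we let $W^u_B(q)$ be the component of $q$ in $W^u(q)\cap B$, for the intrinsic
topology of $W^u(q)\simeq\cc$.

\begin{mainthm}
Let $f$ be an automorphism of a K3 surface $X$ with positive entropy. Assume that there exist a
coordinate ball $B$ meeting $J^*$ and a constant $A$ such that for every saddle point $q\in B\cap J^*$,
the curve $W^u_B(q)$ is properly embedded in $B$ and has area at most $A$.
Then $(X,f)$ is a Kummer example.
\end{mainthm}

The converse is clear: in a Kummer example $J^*=X$, and unstable manifolds are locally parallel lines away from
the exceptional curves. The surface is not assumed to be projective. Passing to $f^{-1}$ gives the same
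statement for stable manifolds.

\begin{corintro}\label{cor:hyperbolic}
Let $f$ be a positive entropy automorphism of a compact K\"ahler surface $X$ which is not rational.
If $f$ is hyperbolic on $J^*$, then $X$ is a torus, so that $J^*=J=X$ and $f$ is Anosov. In particular, a positive
entropy automorphism of a K3 or Enriques surface is never hyperbolic on $J^*$.
\end{corintro}

The currents $T^\pm$ always have a laminar structure in a weak, measurable sense \cite{cantat k3, de thelin dinh}.
Our second corollary says that this cannot be improved anywhere on $J^*$.

\begin{corintro}\label{cor:laminar}
Let $f$ be an automorphism of a K3 surface $X$ with positive entropy. If $T^+$ or $T^-$ is uniformly
laminar near some point of $J^*$, then $(X,f)$ is a Kummer example.
\end{corintro}

The hypothesis of the Main Theorem is a local version of the bounded area condition in Bedford and
Smillie's theory of quasi-expansion \cite{bs8}; see also \cite{bedford dujardin} for related geometric conditions in
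$\cc^2$. It allows for tangencies, and it makes no reference to expansion rates. Its one-dimensional
counterpart holds for every rational map whose postcritical set is not dense in the Julia set, hence for
all Misiurewicz maps. On K3 surfaces, by contrast, only the analogues of the Latt\`es maps survive.

Earlier characterizations of Kummer examples start from a global geometric structure or from
the regularity of $\mu$. Cantat and Favre \cite{cantat favre} treated automorphisms preserving a
holomorphic foliation of $X$. Cantat and Dupont \cite{cantat dupont} proved that on a projective surface the
absolute continuity of $\mu$ implies that $f$ is a Kummer example, and Filip and Tosatti \cite{filip tosatti} established this
for all K3 surfaces. We use their theorem at the very end: our task is to prove that $\mu$ is
absolutely continuous, starting from a set $J^*$ which could {\em a priori} be a Cantor set.

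The proof has two parts. In Section \ref{sec:foliation} we solve a Dirichlet problem for the Monge--Amp\`ere
equation to show that $J^-$ is laminated near some saddle point. On the other hand, Poincar\'e recurrence forces $J^-$ to
contain the stable manifold of this point. So the lamination is a foliation of an open set,
which is then shown to be holomorphic by adapting an argument of Ghys \cite{ghys}, also used in
\cite{cantat dupont}. In Section \ref{sec:exponents} we deduce that $f$ is linearized by a meromorphic map
defined on the whole of $\cc^2$. Following an idea of Lelong on the order of entire functions, we
compare the growth of $T^+$ along different leaves, and conclude that $\mu$ and the volume have the same Lyapunov
exponents. The corollaries are proved in Section \ref{sec:corollaries}.

We do not treat rational surfaces, and we do not decide whether $J=J^*$ holds for every K3 automorphism.

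\section{Preliminaries}\label{sec:prel}

Until Section \ref{sec:corollaries}, $X$ is a K3 surface and $f$ is an automorphism of entropy
$\log d>0$. The results of this section hold for every such $f$.

\subsection{Vocabulary and basic facts}\label{subs:vocabulary}
Let $\Omega$ be a nowhere vanishing holomorphic 2-form on $X$. Then $f^*\Omega$ is a multiple of $\Omega$
by a constant of modulus 1, so $f$ preserves the volume $\vol=\Omega\wedge\overline\Omega$. In particular the
Lyapunov exponents at an Oseledets regular point $x$ are of the form $\pm\chi(x)$ with $\chi(x)\geq 0$, each of real
multiplicity 2. We use the following facts (see \cite{cantat k3, dinh sibony} and the survey \cite{cantat survey}).
\begin{itemize}
\item $T^+$ and $T^-$ are positive closed $(1,1)$-currents with continuous local potentials and nef classes. They satisfy
$f^*T^\pm=d^{\pm1}T^\pm$ and $T^\pm\wedge T^\pm=0$.
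\item $\mu=T^+\wedge T^-$ is an ergodic probability measure which gives no mass to pluripolar sets. It is
the unique measure of maximal entropy (see \cite{de thelin dinh} for the non-projective case). By Ruelle's inequality its
exponent satisfies $2\chi_\mu\geq\log d$. By Katok's closing lemma \cite{katok}, every point of $J^*$ is a limit of saddle points.
\item If $\Delta$ is a holomorphic disk, the restriction $T^\pm\rest{\Delta}$ is the Laplacian of the restriction of a local
potential. It depends continuously on $\Delta$. If $\varphi\geq0$ is a test function on $\Delta$, then
\begin{equation}\label{eq:equid}
d^{-n}(f^n)_*\big(\varphi[\Delta]\big)\underset{n\to\infty}{\longrightarrow}\Big(\int\varphi\; T^+\rest{\Delta}\Big)\,T^-.
\end{equation}
\item The class of $T^++T^-$ is big and nef, and the curves on which it has degree zero are the
periodic curves. They are finite in number; let $C$ be their union. By the theorem of Collins and Tosatti \cite{collins tosatti},
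this class contains a K\"ahler current which is smooth outside $C$. In other words, there exist a K\"ahler form $\omega$ and a
function $\rho\leq 0$, locally bounded on $X\setminus C$ and locally plurisubharmonic up to a continuous function, such that
\begin{equation}\label{eq:rho}
T^++T^-+dd^c\rho\geq\omega .
\end{equation}
\end{itemize}
None of $T^\pm$, $\mu$ and $C$ is affected when $f$ is replaced by a positive iterate.

Let $\sad$ be the set of saddle periodic points outside $C$. Since $\mu(C)=0$, we have $J^*\subset\overline\sad$.
For $p\in\sad$, the manifolds $W^s(p)$ and $W^u(p)$ are injectively immersed copies of $\cc$, disjoint from $C$.
An {\em unstable curve} is an intrinsically open subset of $W^u(p)$, for some $p\in\sad$.
We write $D_r$ for the disk of radius $r$ about $0$ in $\cc$, and $\dd=D_1$.

\subsection{A Schwarz lemma}
The next lemma is a variant of Sibony's hyperbolicity criterion \cite{sibony}. It is close to the description of the
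Fatou set in terms of $T^\pm$ due to Dinh--Sibony, Moncet and Ueda (see \cite{cantat survey}).

\begin{lem}\label{lem:schwarz}
Let $\bb$ be the unit ball of $\cc$ or $\cc^2$, let $K\subset X\setminus C$ be compact, and let $M,\eta>0$.
There exists $r>0$ with the following property. If $g:\bb\to X$ is holomorphic, $g(0)\in K$, and
$g^*(T^++T^-)=dd^cv$ with $\abs{v}\leq M$, then $g(r\bb)\subset B(g(0),\eta)$.
\end{lem}

\begin{proof}
We may assume that $2\eta<\dist(K,C)$. Using finitely many charts and a cut-off function, we find for every $a\in K$ a function
$\ell_a\leq0$ on $X$ such that $\ell_a=\log\dist(\cdot,a)+O(1)$ and $\e\,dd^c\ell_a\geq-\omega$, with $\e>0$ and the $O(1)$
independent of $a$. Put $\rho_a=\rho+\e\ell_a$, where $a=g(0)$. By \eqref{eq:rho}, the function $\rho_a\circ g+v$ is
plurisubharmonic. It is bounded above by $M$, and near the origin it is at most $\e\log\norm{\zeta}+O(1)$. By the
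maximum principle it is at most $M+\e\log\norm{\zeta}$ on $\bb$. Hence $\rho_a\circ g\leq 2M+\e\log r$ on $r\bb$.
Now $\rho_a$ is bounded below on the sphere $\fr B(a,\eta)$, uniformly in $a$. So if $r$ is small, the
connected set $g(r\bb)$ does not meet this sphere.
\end{proof}

Suppose that $T^+$ vanishes on a small disk or ball. There we have $(f^n)^*(T^++T^-)=d^{-n}T^-$, so the lemma
applies to the maps $f^n$, $n\geq0$, with a constant $M$ independent of $n$. Likewise it applies to the maps $f^{-n}$ where
$T^-$ vanishes.

\subsection{Stable and unstable manifolds}
The following facts go back to \cite{bls} for polynomial automorphisms, and are well known on projective surfaces
\cite{cantat survey}. We give proofs which do not require projectivity.

\begin{lem}\label{lem:saddles}
Let $p\in\sad$. Then:
\begin{enumerate}[(i)]
\item $T^-$ vanishes on $W^u(p)$, and $p$ belongs to the support of $T^+\rest{W^u(p)}$;
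\item $W^u(p)$ is a dense subset of $J^-$;
\item the support of $T^+\rest{W^u(p)}$ is contained in $J^*$.
\end{enumerate}
The symmetric statements hold for $W^s(p)$. In particular $J^*=\overline\sad$.
\end{lem}

\begin{proof}
We may assume that $p$ is fixed. If $\Delta\Subset W^u(p)$, the mass of $T^-$ on $\Delta$ is $d^{-n}$ times its mass on
$f^{-n}(\Delta)$. The latter is bounded, so $T^-\rest{\Delta}=0$. If $T^+$ vanished on a neighborhood of $p$ in $W^u(p)$, then by
Lemma \ref{lem:schwarz} the derivatives of $f^n\rest{W^u(p)}$ at $p$ would be bounded, which is absurd. This proves (i).

If $x\in W^u(p)$, its backward orbit is relatively compact in $X\setminus C$. Also $Df^{-n}(x)$ is unbounded, since it
preserves volume and contracts $T_xW^u(p)$. By Lemma \ref{lem:schwarz}, $T^-$ cannot vanish near $x$. Thus $W^u(p)\subset J^-$,
and density follows from (i) and \eqref{eq:equid}.

For (iii), choose coordinates $(z,w)\in\dd^2$ on a small neighborhood of $p$, in which $W^s_\loc(p)=\set{w=0}$ and
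$W^u_\loc(p)=\set{z=0}$. By the standard local theory of saddles, for $n\geq 1$ and $(z,w)\in\dd^2$ there is a unique orbit
segment $(x_{-n},\dots,x_n)$ in $\dd^2$ such that the first coordinate of $x_{-n}$ is $z$ and the second coordinate of $x_n$ is
$w$. The map $\Psi_n(z,w)=x_0$ is holomorphic and injective, and we have
$f^{-n}\circ\Psi_n\to(z,0)$ and $f^n\circ\Psi_n\to(0,w)$ uniformly. Since potentials are continuous,
$$d^{2n}\,\Psi_n^*\mu=(f^{-n}\circ\Psi_n)^*T^-\wedge(f^n\circ\Psi_n)^*T^+\longrightarrow
T^-\rest{W^s_\loc(p)}\otimes T^+\rest{W^u_\loc(p)} .$$
The first factor of the limit is non-zero. So if $(0,w_0)$ is in the support of the second one, there exist $(z_n,w_n)$ with
$w_n\to w_0$ and $\Psi_n(z_n,w_n)\in J^*$. Applying $f^n$ we get that $(0,w_0)\in J^*$, and (iii) follows by invariance.
\end{proof}

\begin{lem}\label{lem:hurwitz}
Let $Z$ and $Z'$ be analytic curves in some open set. Assume that each of them is the support of a limit of
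properly embedded unstable curves of this open set. Then $Z\cap Z'$ has no isolated point.
\end{lem}

\begin{proof}
Unstable manifolds are injectively immersed, and are pairwise equal or disjoint. So two unstable curves through
a given point have the same germ at this point. On the other hand, an isolated point of $Z\cap Z'$ would give rise to
isolated intersection points between the approximating curves, by the persistence of proper intersections.
\end{proof}

\subsection{The two Julia sets}
We now establish the two facts whose confrontation drives the proof. The first one says that $J^-$ is large.

\begin{prop}\label{prop:recurrence}
We have $J^+\setminus C=J^-\setminus C$. In particular $W^s(p)\subset J^-$ for every $p\in\sad$.
\end{prop}

\begin{proof}
Let $B\Subset X\setminus(C\cup J^-)$ be a coordinate ball. By symmetry it is enough to show that $T^+=0$ on $B$.
By Poincar\'e recurrence there exist $x\in B$ and $n_k\to\infty$ such that $f^{-n_k}(x)\to x$. By Lemma \ref{lem:schwarz} we may
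assume that $f^{-n_k}$ converges near $x$. The limit fixes $x$ and preserves volume, so it is locally invertible.
We may also assume that $m_k=n_{k+1}-n_k$ tends to infinity. Then $f^{-m_k}=f^{-n_{k+1}}\circ(f^{-n_k})^{-1}$ converges to the
identity near $x$.

Let $E\subset B$ be the open set of points near which $f^{-m_k}\to\mathrm{id}$, and let $y\in\overline E\cap B$. By Lemma
\ref{lem:schwarz} there is a radius $r>0$ such that, for every $y'\in E$ close to $y$ and all large $k$, $f^{-m_k}$ maps
$B(y',r)$ into $B$. By Vitali's theorem $B(y',r)\subset E$, hence $y\in E$. Therefore $E=B$, and on $B$ we get
$T^+=\lim(f^{-m_k})^*T^+=\lim d^{-m_k}T^+=0$.
\end{proof}

The second fact says that an unstable manifold cannot come close to a suitable part of $J^*$ without meeting $J^*$ nearby.

\begin{prop}\label{prop:dirichlet}
Let $B$ be a small coordinate ball meeting $J^*$. There exists an open set $O\subset B$ meeting $J^*$ such that for every $p\in\sad$,
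every intrinsic component of $W^u(p)\cap B$ which meets $O$ also meets $J^*$.
\end{prop}

\begin{proof}
Let $u$ be a continuous potential of $T^++T^-$ near $\overline B$, so that $(dd^cu)^2=2\mu$. By \cite{bedford taylor} there is
a continuous function $\hat u\geq u$ on $\overline B$, plurisubharmonic in $B$, such that $(dd^c\hat u)^2=0$ in $B$ and $\hat u=u$ on $\fr B$.
Put $O=\set{u<\hat u}$. It is non-empty because $\mu(B)>0$. If it did not meet $J^*$, we would have $(dd^cu)^2=0$ in $O$ and
$u=\hat u$ on $\fr O$. The comparison principle would give $u\geq \hat u$ in $O$, which is absurd.

Let $\psi:\cc\to W^u(p)$ be a parameterization and let $W$ be a component of $\psi^{-1}(B)$ such that $\psi(W)\cap J^*=\emptyset$.
By Lemma \ref{lem:saddles}, $u\circ\psi$ is harmonic on $W$. So $(\hat u-u)\circ\psi$ is subharmonic, non-negative and bounded on $W$,
and tends to $0$ on $\fr W$. Its extension by $0$ is a bounded subharmonic function on $\cc$, hence a constant. As $W\neq\cc$ by Liouville's
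theorem, this constant is $0$. Thus $\psi(W)\cap O=\emptyset$.
\end{proof}

\section{Proof of the main theorem: construction of a foliation}\label{sec:foliation}

From now on $f$, $B$ and $A$ are as in the Main Theorem. By Lemma \ref{lem:saddles}, the hypothesis applies to every $q\in\sad\cap B$.

\begin{step}\label{step:graphs}
There exist $p_0\in\sad$ and coordinates $(z,w)\in\dd^2$ centered at $p_0$ such that for every $q\in\sad$ close to $p_0$, the set
$W^u_B(q)\cap\dd^2$ is a graph $z=\gamma(w)$ over $\dd$, with $\abs{\gamma}\leq1/2$.
\end{step}

\begin{proof}
Fix a ball $B'\Subset B$ meeting $\sad$. By Lelong's inequality there exists $c>0$ such that every closed analytic curve in $B$ which meets
$B'$ has area at least $c$. Let $A^*$ be the supremum of the area of $W^u_B(q)$ for $q\in\sad\cap B'$. Choose $p_0\in\sad\cap B'$ such that
the area of $W^u_B(p_0)$ is greater than $A^*-c$.

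Let $q_k\in\sad$ tend to $p_0$. By Bishop's theorem, the currents $[W^u_B(q_k)]$ converge along a subsequence to an effective
analytic cycle $Z$ of mass at most $A^*$, and their supports converge too. Since $Z$ passes through $p_0$, Lemma \ref{lem:hurwitz}
shows that it contains the irreducible curve $W^u_B(p_0)$. Write $Z=[W^u_B(p_0)]+Z'$. The effective cycle $Z'$ has mass less than $c$, so it
does not meet $B'$. We conclude that in $B'$, the curve $W^u_B(q)$ converges to $W^u_B(p_0)$ with multiplicity 1 as $q\to p_0$.
Any small bidisk in which $W^u_B(p_0)=\set{z=0}$ has the required property.
\end{proof}

\begin{step}\label{step:foliation}
There exist $p\in\sad$, coordinates $(z,w)$ centered at $p$ with $W^s_\loc(p)=\set{w=0}$, and a neighborhood $V$ of $p$ which is
a disjoint union of holomorphic graphs, called {\em leaves},
$$L_c=\set{z=\gamma_c(w),\ \abs{w}<1},\qquad \gamma_c(0)=c,\quad \abs{c}<1,$$
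such that $L_0\subset W^u(p)$ and:
\begin{enumerate}[(a)]
\item $T^-$ vanishes on every leaf;
\item if $n\in\zz$ and both $x$ and $f^n(x)$ lie in $V$, then $f^n$ maps the germ at $x$ of the leaf through $x$ into the leaf through $f^n(x)$.
\end{enumerate}
\end{step}

\begin{proof}
Let $B''\subset\dd^2$ be a small ball about $p_0$, and let $\mathcal L$ be the closure of the family of graphs given by Step \ref{step:graphs}
for $q\in\sad\cap B''$. This is a compact family of graphs, which are pairwise disjoint by Lemma \ref{lem:hurwitz}. Their union $\abs{\mathcal L}$ is
closed in $\dd^2$ and contains $J^*\cap B''$.

Let $O\subset B''$ be given by Proposition \ref{prop:dirichlet}. A component of $W^u(p_0)\cap B''$ which meets $O$ contains a point of $J^*$,
hence a point of some graph of $\mathcal L$. By Lemma \ref{lem:hurwitz} and analytic continuation, it is contained in this graph.
Since $W^u(p_0)$ is dense in $J^-$, we infer that
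$$J^-\cap O\subset\abs{\mathcal L}.$$
Pick $p\in\sad\cap O$. By Proposition \ref{prop:recurrence}, $W^s_\loc(p)$ is contained in $J^-\cap O$. So {\em every} point of $W^s_\loc(p)$ lies on a
graph of $\mathcal L$. As this point tends to $p$, the graph tends to the graph through $p$, which lies in $W^u(p)$ and is transverse to $W^s_\loc(p)$.
Choosing suitable coordinates at $p$ and rescaling them, we obtain the disjoint graphs $L_c$. They form a holomorphic motion of the unit disk.
By the $\lambda$-lemma \cite{mss}, the map $(c,w)\mapsto(\gamma_c(w),w)$ is continuous, so it is a homeomorphism onto an open set $V$.
The leaves are limits of unstable curves. Hence (a) follows from Lemma \ref{lem:saddles} and (b) from Lemma \ref{lem:hurwitz}.
\end{proof}

The rest of the proof uses only the conclusion of Step \ref{step:foliation}. We replace $f$ by an iterate which fixes $p$. We also shrink $V$,
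so that it is relatively compact in a coordinate chart disjoint from $C$ in which $T^\pm$ have bounded potentials.
Recall from \cite{mss} that each map $c\mapsto\gamma_c(w)$ is quasiconformal.

We use $w$ as a coordinate on the leaves. When $x$ and $f^{-n}(x)$ both lie in $V$, we let $a_n(x)$ be the derivative of $f^{-n}$ at $x$ along the leaf.

\begin{step}\label{step:contraction}
There exist a neighborhood $V_0$ of $p$ and an integer $N$ such that $\abs{a_n(x)}\leq1/2$ whenever $n\geq N$ and both $x$ and $f^{-n}(x)$ lie in $V_0$.
\end{step}

\begin{proof}
Fix a compact neighborhood $K\subset V$ of $p$. By (a), Lemma \ref{lem:schwarz} applies to the restrictions of the $f^{-n}$, $n\geq0$, to the leaves,
with a uniform constant. Thus there exists a small $r>0$ with the following property: if $x$ and $f^{-n}(x)$ lie in $K$, the disk $\Delta$ of
radius $r$ about $x$ in its leaf is mapped by $f^{-n}$ into $V$. By (b) it is then mapped univalently into a single leaf. The mass of $T^+$ on
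$f^{-n}(\Delta)$ is $d^{-n}$ times its mass on $\Delta$, so it is $O(d^{-n})$, uniformly in $x$.

By Lemma \ref{lem:saddles}, $T^+$ has positive mass on $L_0\cap\set{\abs{w}<r/16}$. Hence its mass on $L_c\cap\set{\abs{w}<r/16}$ is at least
some $m>0$ for all small $c$. Let $V_0\subset K$ be the union of these disks. Assume that $x$ and $f^{-n}(x)$ lie in $V_0$ and that $\abs{a_n(x)}>1/2$.
By Koebe's theorem, $f^{-n}(\Delta)$ contains the disk of radius $r/8$ about $f^{-n}(x)$ in its leaf, which has mass at least $m$.
This is impossible when $n$ is large.
\end{proof}

Given an open neighborhood $V'\subset V_0$ of $p$, we say that $x\in V'$ is {\em typical} if it is Oseledets regular, and if the times
$n_1<n_2<\cdots$ at which $f^{-n}(x)\in V'$ have a positive asymptotic frequency. By the theorems of Birkhoff and Oseledets, almost
every point of $V'$ is typical, for $\vol$ as well as for $\mu$. Step \ref{step:contraction} and the chain rule give $\abs{a_{n_{jN}}(x)}\leq2^{-j}$.
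So the tangent direction to the leaf is exponentially contracted in the past, and for typical $x$ we get
\begin{equation}\label{eq:typical}
\lim_{j\to\infty}\frac{n_{j+1}}{n_j}=1\quad\text{ and }\quad\lim_{j\to\infty}\frac1{n_j}\log\abs{a_{n_j}(x)}=-\chi(x)<0 .
\end{equation}

\begin{step}\label{step:holomorphic}
The foliation by the leaves $L_c$ is holomorphic near $p$.
\end{step}

\begin{proof}
For a leaf $L=L_c$, let $\mathcal K(L)$ be the set of all locally uniform limits, in the spherical metric, of the ratios
$$\frac{\gamma_{c''}-\gamma_c}{\gamma_{c'}-\gamma_c}\qquad\text{as }c',c''\to c,\quad\text{with } c,c',c''\text{ distinct}.$$
We view them as functions on $L$. These ratios omit $0$, $1$ and $\infty$, so by Montel's theorem they form a normal family. In particular, the spherical
derivative $\kappa^\#$ of any $\kappa\in\mathcal K(L)$ is bounded on $L\cap V_0$ by a constant $M_0$ which does not depend on $L$.

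We claim that if $x\in L$ and $f^{-n}(x)$ lies on a leaf $\tilde L$, then near $x$ every $\kappa\in\mathcal K(L)$ is of the form
$\tilde\kappa\circ f^{-n}$, with $\tilde\kappa\in\mathcal K(\tilde L)$. Indeed, take coordinates $(\xi,w)$ with $\xi=z-\gamma_c(w)$ near $x$, and
the analogous coordinates along $\tilde L$. Then $f^{-n}$ reads
$$(\xi,w)\longmapsto\big(\xi\,e(w)+O(\xi^2),\ G(w)+O(\xi)\big),$$
where $e$ does not vanish. By (b), a nearby leaf $\xi=\eta(w)$ is mapped into a leaf $\xi=\tilde\eta(w)$. As the first leaf tends to $L$, the second one tends
to $\tilde L$, so the derivative of $\tilde\eta$ tends to $0$ locally uniformly. It follows that near $x$,
$$\tilde\eta(G(w))=\eta(w)\,e(w)\,(1+o(1)).$$
The factor $e(w)$ cancels in the quotient of two such relations, and the claim follows by extracting a subsequence.

If $x\in L$ is typical for $V'=V_0$, we deduce that $\kappa^\#(x)\leq M_0\abs{a_{n_j}(x)}$ for every $j$, so $\kappa^\#(x)=0$.
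Since quasiconformal maps preserve null sets, Fubini's theorem shows that for almost every small $c$, the leaf $L_c$ contains a set of typical points of
positive area. For such a $c$, all the functions in $\mathcal K(L_c)$ are therefore constant.

Now fix $w$ and let $h(c)=\gamma_c(w)$. Since $\gamma_c(0)=c$, the previous paragraph shows that for almost every small $c$,
$$\frac{h(c+i\e)-h(c)}{h(c+\e)-h(c)}\underset{\e\to0}{\longrightarrow}i .$$
Being quasiconformal, $h$ is almost everywhere differentiable with invertible differential. So $\overline\fr h=0$ almost everywhere near $0$, and
$h$ is holomorphic there. Thus $\gamma_c(w)$ is holomorphic in $(c,w)$ for small $c$.
\end{proof}

\section{Proof of the main theorem: Lyapunov exponents}\label{sec:exponents}

By Step \ref{step:holomorphic} the foliation has a holomorphic first integral $s$ near $p$. We choose it so that its restriction to $W^s_\loc(p)$ is
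a linearizing coordinate. Let $t$ be the holomorphic function which vanishes on $W^s_\loc(p)$ and satisfies $\Omega=ds\wedge dt$.
Then $(s,t)$ is a system of coordinates near $p$. We denote its inverse by $\Phi:D_r\times D_r\to V$.

Any germ of an iterate of $f$ between two points of this chart preserves the foliation $\set{s=\mathrm{const}}$, and multiplies $ds\wedge dt$ by a constant.
So it has the form
\begin{equation}\label{eq:affine}
(s,t)\longmapsto\big(g(s),\ a(s)\,t+b(s)\big).
\end{equation}
The point is that it is {\em affine} in $t$. For $f$ itself at $p$, this gives
\begin{equation}\label{eq:linear}
f\circ\Phi(s,t)=\Phi(\alpha s,\beta t),\quad\text{ with }\abs{\alpha}<1<\abs{\beta}.
\end{equation}

Fix an open neighborhood $V'\subset V_0\cap\Phi(D_{r/4}\times D_{r/4})$ of $p$. We choose it so small that the mass of $T^+$ on $\Phi(\set{s}\times D_{r/2})$ lies between two
positive constants $m_1$ and $m_2$ whenever this disk meets $V'$. From now on the word ``typical'' refers to $V'$.

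\begin{step}\label{step:extension}
The map $\Phi$ extends to a meromorphic map from $\cc^2$ to $X$. It is holomorphic near $\cc\times\set{0}$, and near $\set{s_0}\times\cc$ for
every typical point $x=\Phi(s_0,t_0)$.
\end{step}

\begin{proof}
Let $x=\Phi(s_0,t_0)$ be typical and let $n=n_j$ be one of its return times. The germ $A_n=\Phi^{-1}\circ f^{-n}\circ\Phi$ at $(s_0,t_0)$ has the form
\eqref{eq:affine}, so it is defined for $s$ close to $s_0$ and {\em all} $t\in\cc$. Its slope $\tau_n=\abs{a(s_0)}$ is equal to $\abs{a_n(x)}$ up to a factor
bounded above and below. Since $A_n(s_0,t_0)\in D_{r/4}\times D_{r/4}$, the formula
\begin{equation}\label{eq:extension}
\Phi=f^n\circ\Phi\circ A_n
\end{equation}
extends $\Phi$ holomorphically to a neighborhood of $\set{s_0}\times\set{\abs{t-t_0}\leq r/(2\tau_n)}$. By \eqref{eq:typical}, $\tau_{n_j}\to0$. So for every $R$,
the map $\Phi$ extends to $U\times D_R$ for some disk $U$ centered at $s_0$.

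These extensions agree on their overlaps by analytic continuation. Together they define a holomorphic map on a complete Hartogs domain
$\mathcal D\subset D_r\times\cc$, which contains $D_r\times D_r$ and $E\times\cc$, where $E$ is the set of first coordinates of typical points. The set $E$ has positive area.

The envelope of holomorphy of $\mathcal D$ is $D_r\times\cc$. Indeed, if $\sum F_k(s)t^k$ is holomorphic on $\mathcal D$, the upper semicontinuous
regularization of $\limsup\frac1k\log\abs{F_k}$ is subharmonic or identically $-\infty$. It equals $-\infty$ on $E$, so the second case occurs, and
by Hartogs' lemma the series converges locally uniformly on $D_r\times\cc$.

By a theorem of Ivashkovich \cite{ivashkovich}, every meromorphic map from a domain in a Stein manifold to a compact K\"ahler manifold extends meromorphically to the
envelope of holomorphy. So $\Phi$ extends to $D_r\times\cc$, where it still satisfies \eqref{eq:linear}. Finally the formula
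$\Phi(s,t)=f^{-n}\circ\Phi(\alpha^ns,\beta^nt)$ extends it to $\cc^2$. The same formula shows that $\Phi$ is holomorphic near $\cc\times\set{0}$, and that
$\Phi(\cdot,0)$ parameterizes $W^s(p)$.
\end{proof}

\begin{step}\label{step:order}
For $\vol$-almost every $x\in V'$ we have $\chi(x)=\chi_\mu$.
\end{step}

\begin{proof}
We show that the order of growth of $\Phi^*T^+$ along the line $\set{s}\times\cc$ is essentially independent of $s$, and that it determines the exponent.
The first part is a version of Lelong's theorem on the relative order (see \cite[Chap.~1]{lelong gruman}).

The indeterminacy set of $\Phi$ is discrete. The positive closed $(1,1)$-current $\Phi^*T^+$ extends across it, so it is equal to $dd^cv$ for some
plurisubharmonic function $v$ on $\cc^2$. Since $T^+$ vanishes on $W^s(p)$, the function $v(s,0)$ is harmonic. Subtracting it, we may assume that $v(s,0)=0$. Then
$$\mathcal N(s,t)=\frac1{2\pi}\int_0^{2\pi}v(s,te^{i\theta})\,d\theta$$
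is plurisubharmonic, vanishes for $t=0$, and is a non-decreasing function of $\abs{t}$. Hence for every $k\geq0$ the set $\set{\mathcal N<e^k}$ is a pseudoconvex Hartogs domain
$\set{\abs{t}<R_k(s)}$ over $\cc$. This means that $-\log R_k$ is subharmonic or identically $-\infty$. Put
$$\sigma(s)=\limsup_{k\to\infty}\ -\frac1k\log R_k(s).$$
Since $R_k\geq R_0>0$, this sequence is locally uniformly bounded above, and $\sigma\leq0$. The upper semicontinuous regularization $\sigma^*$ is
thus subharmonic and bounded above on $\cc$, or identically $-\infty$. In either case it is constant. By Cartan's theorem $\sigma=\sigma^*$ outside a polar set, so
\begin{equation}\label{eq:constant}
\sigma\text{ is constant outside a polar subset of }\cc .
\end{equation}

Let us now compute $\sigma(s_0)$ when $x=\Phi(s_0,t_0)$ is typical. Let $\nu(R)$ be the mass of $\Phi^*T^+$ on $\set{s_0}\times D_R$. For a return time $n=n_j$, consider the
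set of those $t$ for which the second coordinate of $A_n(s_0,t)$ lies in $D_{r/2}$. It is a disk which contains $D(t_0,r/(4\tau_n))$ and is contained in
$D(t_0,r/\tau_n)$. By \eqref{eq:extension} and the relation $(f^n)^*T^+=d^nT^+$, its mass lies between $m_1d^n$ and $m_2d^n$. So for large $j$,
$$\nu\Big(\frac r{8\tau_{n_j}}\Big)\leq m_2\,d^{n_j}\quad\text{ and }\quad\nu\Big(\frac{2r}{\tau_{n_j}}\Big)\geq m_1\,d^{n_j}.$$
Since $\nu$ is non-decreasing, \eqref{eq:typical} implies that $\log\nu(R)/\log R$ tends to $\log d/\chi(x)$ as $R\to\infty$. By Jensen's formula,
$$\nu(R/e)\leq\mathcal N(s_0,R)\leq\mathcal N(s_0,1)+\nu(R)\log R\qquad\text{for }R\geq1,$$
so $\log\mathcal N(s_0,R)/\log R$ has the same limit. Therefore
$$\sigma(s_0)=-\frac{\chi(x)}{\log d}.$$

By \eqref{eq:constant}, $\chi$ takes a single value on the set of typical points, outside a pluripolar subset of $V'$. This subset is negligible for both $\mu$ and $\vol$.
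Since $p\in J^*$ we have $\mu(V')>0$, so the value in question is $\chi_\mu$.
\end{proof}

\begin{step}
Conclusion.
\end{step}

Let $\lambda$ be the normalized restriction of $\vol$ to the invariant open set $\bigcup_{n\in\zz}f^n(V')$. It is an absolutely continuous invariant probability measure.
By Step \ref{step:order}, its positive Lyapunov exponent is equal to $\chi_\mu$ almost everywhere, with real multiplicity 2. Pesin's entropy formula \cite{pesin} gives
$$h_\lambda(f)=2\chi_\mu\geq\log d .$$
So $\lambda$ is a measure of maximal entropy, and by uniqueness $\mu=\lambda$. In particular $\mu$ is absolutely continuous. Since $\mu$ is also the measure of maximal
entropy of the automorphism we started with, we can apply to the latter the theorem of Filip and Tosatti \cite{filip tosatti} (due to Cantat and Dupont
\cite{cantat dupont} in the projective case): a positive entropy automorphism of a K3 surface whose measure of maximal entropy is absolutely continuous is a Kummer example.
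\qed

\section{Proof of the corollaries}\label{sec:corollaries}

\begin{proof}[Proof of Corollary \ref{cor:hyperbolic}]
By Cantat's classification \cite{cantat cras}, the minimal model $X_0$ of $X$ is a torus, a K3 surface or an Enriques surface, and $f$ descends to an automorphism
of $X_0$. Let $Y$ be the K3 double cover of $X_0$ in the Enriques case, and $Y=X_0$ otherwise. Then $f$ lifts to $Y$. The measures of maximal entropy on $X$, $X_0$ and $Y$
correspond to each other, and give no mass to curves.

If $Y$ is a torus, this measure is the Haar measure. Assume that $Y$ is a K3 surface. Since $f$ is hyperbolic on $J^*$, the local unstable manifolds of the points
of $J^*$ form a compact family of embedded disks of uniform size. So the hypothesis of the Main Theorem holds on $Y$, in any small ball centered at a point of its Julia set
$J^*$ which does not lie over a blown-up point. Hence the automorphism of $Y$ is a Kummer example. In both cases the measure of maximal entropy has full support.
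Thus $J^*=X$ and $f$ is Anosov.

An Anosov automorphism has no periodic smooth rational curve. Indeed, for any M\"obius transformation there is a non-zero tangent vector whose two-sided orbit is bounded,
whereas an Anosov diffeomorphism has no such vector. The exceptional curves of $X\to X_0$ are periodic, so $X=X_0$, and the automorphism of $Y$ is Anosov as well.
Now a Kummer example on a K3 surface does have periodic smooth rational curves: the finite group cannot act freely on the torus, because $Y$ is simply connected, and
the curves resolving the singularities of the quotient are periodic. So $X=Y$ is a torus.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:laminar}]
Replacing $f$ by $f^{-1}$ if needed, we assume that in some bidisk meeting $J^*$ we have $T^-=\int[L_c]\,dm(c)$, where the $L_c$, $c\in\supp(m)$, are disjoint
graphs $z=\gamma_c(w)$ whose union is $J^-$. The measure $m$ has no atoms, because $T^-$ has continuous potentials. Up to a pluriharmonic function, a local potential
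is $\int\log\abs{z-\gamma_c(w)}\,dm(c)$. It follows that $T^-$ vanishes on every leaf. It also follows that a holomorphic disk on which $T^-$ vanishes
cannot have an isolated intersection with a leaf: otherwise it would meet all nearby leaves, and would carry positive mass.

Pick $p\in\sad$ in the bidisk. By the last remark, the leaf through $p$ coincides with $W^u(p)$ near $p$. By Proposition \ref{prop:recurrence}, there is a leaf through every point of
$W^s_\loc(p)$. As in Step \ref{step:foliation}, the leaves thus foliate a neighborhood $V$ of $p$, and (a) holds. Since $T^-$ vanishes on the image of a leaf under any
iterate of $f$, (b) holds too. The conclusion of Step \ref{step:foliation} is therefore satisfied, and the remaining steps apply without change.
\end{proof}

\end{document}
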